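\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\V}{\mathbb V}
\newcommand{\kk}{\Bbbk}
\newcommand{\E}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GS}{GS}

\title{Quantum Satake in all types: a toric realization}
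\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Elias and Thomas proved that, for generic $q$, the representations of $U_q(\mathfrak{sl}_n)$ form the degree zero part of a category of graded bimodules over rings of symmetric polynomials. The deformed Cartan matrix behind their theorem has no counterpart outside type $A$. We prove a degree zero equivalence for every simple Lie algebra, replacing the reflection representation by the closure of a maximal torus in the Vinberg monoid. After adjoining a root of $q$, the equivalence holds over $\Z[q^{\pm1}]$, and over every field in which $q$ is not a root of unity. Its target is defined without reference to the quantum group, by a purity condition on bimodules. The type $A$ equivalence is recovered by specialization.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum Satake in type $A$}

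In \cite{El}, Elias deformed the Cartan matrix of type $\tilde A_{n-1}$ and proposed that the resulting maximally singular Soergel bimodules describe the representations of $U_q(\mathfrak{sl}_n)$. The comparison is a \emph{degree zero equivalence}. That is, it respects tensor products, it identifies maps of representations with bimodule maps of degree zero, there are no maps of negative degree, and every indecomposable bimodule in the target is reached up to shift. Elias proved this for $n=2,3$. Elias and Thomas \cite[\S5.5]{ET} proved it for all $n$ over a finite extension of $\Q(q)$, by checking the relations of the web category.

Both the statement and the proof are tied to type $A$. The other affine Coxeter graphs are trees, so their Cartan matrices do not deform, and for this reason \cite[\S1.2]{El} considers a similar construction in other types unlikely.

One can instead let translations act on a torus by powers of $q$. This leads to the $K$-theoretic Satake conjecture of Cautis and Kamnitzer \cite{CK}, which they proved for $\mathrm{SL}_n$, and to $K$-theory Soergel bimodules \cite{Eb,EE}. That setting makes sense in all types, but it has no grading. It is meant to describe equivariant $\mathcal O_q(G)$-modules, and \cite[\S1.2]{CK} points out that it offers no means of singling out the maps of $U_q(\g)$-modules. In this paper we restore the grading, and obtain $\Rep U_q(\g)$ itself for every simple $\g$.

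\subsection{The toric realization}

We regard the polynomial ring of type $A$ as the ring of functions on the diagonal of the \emph{monoid} of $n\times n$ matrices. In general we use the Vinberg monoid \cite{Vi}. The closure of its maximal torus has coordinate ring
\[
R=\bigoplus_{d\in P}\operatorname{span}\{e^{(d,\lambda)} : w\lambda\le d\text{ for all }w\in W\},
\]
graded by the weight lattice $P$. The invariant ring $Z=R^W$ is a polynomial ring. A weight $\mu$ acts by $t_\mu e^{(d,\lambda)}=q^{2(\mu,\lambda)}e^{(d,\lambda)}$.

The functor has a short formula. A localization of $R$ is $S=\kk[x_i^{\pm1},y_i]$, with one pair of variables for each simple reflection $s_i$, and $s_i$ exchanges $x_i$ and $y_i$. Put $p_i=q^{(\al_i,\al_i)}$. For a representation $V$, the rule
\[
s_i\star(f\ot v)=s_i(f)\sum_{n\ge0}(y_i-x_i)(p_iy_i-x_i)\cdots(p_i^{n-1}y_i-x_i)\ot F_i^{(n)}v
\]
defines an action of $W$ on $\operatorname{Frac}(S)\ot V$. The invariant elements of $S\ot V$ form a graded free $Z$-module $B_V$. The center of $U_q(\g)$ provides a second action of $Z$.

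Call a graded $Z$-bimodule $B$ \emph{pure} if, roughly, $R\ot_ZB$ is filtered by prescribed rank one modules on the graphs of the $t_\mu$, each in one prescribed degree (Definition \ref{def:pure}). This imitates the characterization of perverse sheaves by weight functors in \cite{MV}. Our main result, Theorem \ref{thm:main}, is that
\begin{quote}
\emph{for every simple $\g$, the functor $V\mapsto B_V$ is a monoidal degree zero equivalence from representations of $U_q(\g)$ to pure $Z$-bimodules.}
\end{quote}
Minuscule representations go to rank one modules over parabolic invariants, as in \cite{ET}. In type $A$, setting $y_i=x_{i+1}$ gives exactly the bimodules of \cite{ET}.

Here is an outline. We construct $B_V$ from the Whittaker coinvariants of a deformed Verma module tensored with $V$. A degree zero morphism is given by Laurent polynomials which are bounded in every direction, hence constant, and this gives fullness. Conversely, a pure bimodule is glued from its weight spaces along certain divisors. The same boundedness shows that the simplest gluing maps are constant operators $E_i$, and that they determine all the others. The Serre relations appear where two divisors cross. No presentation by webs is used.

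\subsection{Remarks on integral forms}

The theorem holds for modules over Lusztig's divided power form, over any noetherian normal domain in which $q$ has infinite order. This includes $\Z[q^{\pm1/D}]$ for a suitable integer $D$, so there is no denominator to invert. The functor stays fully faithful in degree zero when $q$ is specialized to a root of unity, in any characteristic, provided that morphisms are required to respect the generic weight decomposition as in \cite{Ab}.

We do not characterize the essential image at a root of unity. We also give no diagrammatic presentation, and outside type $A$ we construct only the spherical category and not a whole Hecke $2$-category.

\subsection{Sources of the method}

Kostant--Whittaker reduction, its filtration by graphs, and the reduction to rank one come from Bezrukavnikov and Finkelberg \cite{BeF}. Whittaker characters for quantum groups are due to Sevostyanov \cite{Se} and Etingof \cite{Et}. The matrices $A_w$ and $J$ below are versions of the dynamical Weyl group and the fusion matrix \cite{EV}, which were related to geometric Satake in \cite{BrF,GR}. Weyl group actions were built from Verma identities by Kuroki \cite{Ku}. Gluing in codimension one goes back to \cite{AJS}, and reading off Chevalley generators from adjacent weights is in the spirit of \cite{Va}. A quantum Vinberg monoid was studied by Ganev \cite{Ga}. What is new here is the grading of the bimodules by the Vinberg monoid, the notion of purity, and the resulting equivalence.

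\section{Bimodules from the toric realization}\label{sec:toric}

This section defines the target of the functor. The quantum group plays no role in the definition.

\subsection{The rings}

Let $\g$ be simple of rank $r$, with weight and root lattices $P\supset Q$, dominance order $\le$, simple roots $\al_i$ and fundamental weights $\varpi_i$. Short roots have $(\al,\al)=2$. Write $\mu_i=\langle\mu,\al_i^\vee\rangle$, $p_\al=q^{(\al,\al)}$ and $p_i=p_{\al_i}$. The weights
\[
\ep_i=\varpi_i+\sum_{j<i}\langle\al_i,\al_j^\vee\rangle\varpi_j
\]
form a basis of $P$ and satisfy
\begin{equation}\label{eq:euler}
(\ep_i,\al_j)+(\ep_j,\al_i)=(\al_i,\al_j),\qquad (\ep_i,\al_j)=0\ \text{ for } i<j.
\end{equation}
Define $N\in\End(P_\Q)$ by $N\al_i=\ep_i$, and fix $D\ge1$ with $D(NP,P)\subset\Z$. Then also $D(P,P)\subset\Z$.

Throughout, $\kk$ is a noetherian normal domain over $\Z[q^{\pm1/D}]$ in which $q$ has infinite order, and $\F$ is its fraction field.

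\begin{defn}
Let $X=\{(d,\lambda)\in P\times P: d-\lambda\in Q\}$, and embed $Q$ in $X$ as $0\times Q$. The Weyl group acts on $\lambda$. Put
\[
\deg e^{(d,\lambda)}=d,\qquad t_\mu e^{(d,\lambda)}=q^{2(\mu,\lambda)}e^{(d,\lambda)}\quad(\mu\in P),
\]
\[
x_i=e^{(\ep_i,\ep_i)},\qquad y_i=s_ix_i=x_ie^{-\al_i},\qquad a_i=e^{(\al_i,0)}.
\]
Then $\kk[X]=\kk[x_i^{\pm1},y_i^{\pm1}]$. Let $\K$ be its fraction field, and set
\[
S=\kk[x_i^{\pm1},y_i],\qquad R=\bigcap_{w\in W}wS,\qquad Z=R^W.
\]
\end{defn}

The ring $S$ is spanned by the $e^{(d,\lambda)}$ with $\lambda\le d$. The orbit sums of those with $\lambda$ dominant form a basis of $Z$. By triangularity, $Z$ is the polynomial ring on the $a_i$ and the orbit sums of the $e^{(\varpi_i,\varpi_i)}$. Taking orbit sums, we see that every monomial of $R$ other than $1$ has degree of positive height.

Let $\xi_j(d,\lambda)$ be the coefficient of $\al_j$ in $d-\lambda$, and let $\Xi=\bigcup_jW\xi_j$. We also write $\xi$ for the monomial valuation on $\K$ attached to $\xi\in\Xi$. Since $\xi(a_k)=\delta_{jk}$ on $W\xi_j$, and a $W$-orbit is the vertex set of its convex hull, each $\xi$ spans an extremal ray of the cone generated by $\Xi$. So the height one primes of the normal toric ring $R$ are of three kinds:
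\begin{itemize}
\item \emph{boundary} primes, one for each $\xi\in\Xi$;
\item \emph{vertical} primes, extended from $\kk$;
\item \emph{horizontal} primes, coming from $\F[X]$.
\end{itemize}

\subsection{Walls}

For a root $\al$ and $m\in\Z$, the element $1-p_\al^me^\al$ is irreducible in $\F[X]$, because $\al$ is primitive in $X$. We call the corresponding horizontal prime a \emph{wall}, or an $\al$-wall. For $k\in\Z\setminus0$, let $H(\mu,\mu+k\al)$ be the wall
\[
p_\al^k\,t_\mu(e^\al)=1.
\]
Say that $\mu,\mu'\in P$ are \emph{linked} at $\pp$ if $t_\mu z\equiv t_{\mu'}z \pmod\pp$ for all $z\in Z$.

\begin{lemma}\label{lem:link}
Let $\pp$ be horizontal and $\mu\ne\mu'$. Assume that $\pp$ is a wall or that $\mu'-\mu\in Q$. Then $\mu,\mu'$ are linked at $\pp$ if and only if $\mu'-\mu$ is an integer multiple of a root and $\pp=H(\mu,\mu')$. In that case some $t_\mu z-t_{\mu'}z$ is a uniformizer of $R_\pp$. In particular, a linkage class at a wall has at most two elements.
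\end{lemma}

\begin{proof}
Put $\gamma=\mu'-\mu$, and let $\tau(f)$ be the class of $t_\mu f$ in the residue field of $\pp$. Since $\F[X]^W=(\F\ot Z)[a_i^{-1}]$, linkage means that $\tau t_\gamma=\tau w$ for some $w\in W$. Equivalently,
\[
\tau(e^{w\lambda-\lambda})=q^{2(\gamma,\lambda)}\qquad\text{for all }\lambda\in P.
\]
As $\pp$ has height one, $w-1$ has rank at most one. As $q$ has infinite order, $\gamma$ is orthogonal to the fixed space of $w$. So $w=s_\al$ and $\gamma=k\al$ with $k\in\Q$, and the condition becomes $q^{k(\al,\al)}\tau(e^\al)=1$. Either assumption forces $k\in\Z$.

The same argument with $\gamma=0$ shows that $\tau$ has trivial stabilizer in $W$, so the quotient by $W$ is \'etale at $\tau$. If $t_{\mu'}$ and $t_\mu s_\al$ agreed on $Z$ modulo $\pp^2R_\pp$, they would therefore agree on $\F[X]$ modulo $\pp^2R_\pp$. This fails on $e^{(\lambda,\lambda)}$ when $\langle\lambda,\al^\vee\rangle=1$.
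\end{proof}

\subsection{The boundary}

Put $m_i(\xi)=\min(\xi(x_i),\xi(y_i))$. There is a unique function $\ell\colon P\times\Xi\to\Z$, additive in the first variable, such that
\begin{equation}\label{eq:ell}
\ell(\mu,\xi_j)=0,\qquad \ell(s_i\mu,s_i\xi)=\ell(\mu,\xi)+\mu_i\,m_i(\xi).
\end{equation}
Uniqueness is clear. Existence is shown in Lemma \ref{lem:bdry}, whose proof does not use this subsection. Define the graded reflexive $R$-module
\[
L_\mu=\{f\in\kk[X]:\xi(f)\ge\ell(\mu,\xi)\text{ for all }\xi\in\Xi\}.
\]

\begin{lemma}\label{lem:liouville}
Let $\al$ be a positive root and $k\ge1$. Suppose that $\chi\in X$ has degree $-kN\al$, and that $\xi(\chi)\ge k\,\ell(\al,\xi)$ whenever $\xi(\al)=0$. Then $\al=\al_i$ is simple and $e^\chi\in x_i^{-k}e^{\Z\al}$.
\end{lemma}

\begin{proof}
We construct a finite set $\Pi_\al$ of monomials of degree $N\al$ such that $\ell(\al,\xi)=-\min\xi(\Pi_\al)$ whenever $\xi(\al)=0$. If $\xi(\al_i)=0$ then $s_i\xi=\xi$, and \eqref{eq:ell} shows that $\Pi_{\al_i}=\{x_i\}$ works. Otherwise write $\al=s_i\beta=\beta+a\al_i$ with $\beta>0$ and $a>0$. By \eqref{eq:ell} we can take $\Pi_\al=s_i(\Pi_\beta)\cdot\{x_i^a,y_i^a\}$.

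For $e^\eta\in\Pi_\al$, the element $\chi+k\eta\in Q$ is nonnegative on every $\xi$ with $\xi(\al)=0$. Restricted to $Q$, these $\xi$ are the rays of the Weyl fan in the hyperplane $\al^\perp$, and they span it positively. So $\chi+k\eta\in\Z\al$. If $\al$ is not simple this is impossible, since two exponents in $\Pi_\al$ differ by $a\al_i$.
\end{proof}

\begin{lemma}\label{lem:ht2}
\begin{enumerate}
\item There is a height two prime $\qq_i$ of $R$ with regular parameters $x_i,y_i$. The boundary primes it contains are $\xi_i$ and $s_i\xi_i$, and $(L_\mu)_{\qq_i}=R_{\qq_i}$.
\item Let $\qq$ be a height two prime containing a boundary prime and an $\al$-wall. Then all walls in $\qq$ are $\al$-walls. Moreover there are $w,i,j$ such that $w\al=\al_i$ and the boundary primes in $w\qq$ are among $\xi_j,s_i\xi_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\lambda=\rho-\varpi_i$. The character $(\lambda+\sum_{j\ne i}\al_j,\lambda)$ is nonnegative on $\Xi$ and vanishes exactly on $\xi_i,s_i\xi_i$, so these span a face. The valuations of $x_i$ and $y_i$ there are $(0,1)$ and $(1,0)$. By \eqref{eq:ell}, $\ell$ vanishes on both rays.

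(2) Suppose that $\qq$ contains just one boundary prime $\xi$. It then gives a height one prime of $\kk[\xi^\perp]$, which must be generated by the equation of the wall, with $\xi(\al)=0$. So the wall is unique. Move $\xi$ to some $\xi_j$, and then make $\al$ simple using the stabilizer of $\xi_j$.

Otherwise $\qq$ corresponds to a face spanned by two rays $\xi,\xi'$. A $\beta$-wall lies in $\qq$ only if $\xi(\beta)\xi'(\beta)<0$. In that case $s_\beta$ fixes an interior point of the face, so it preserves the face and $\xi'=s_\beta\xi$. Hence $\pm\al$ are the only roots changing sign on the face. We may therefore move $\xi$ and $\xi+\xi'$ into the antidominant chamber together, so that $\xi=\xi_j$. The roots vanishing on $\xi+\xi'$ are spanned by simple roots, and $\al_j$ is the only simple root not vanishing on $\xi_j$. Thus $\al_j$ changes sign, and $\al=\pm\al_j$. Apply $s_j$ if necessary.
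\end{proof}

\subsection{Pure bimodules}

All bimodules are $\kk$-central and graded by $P_\Q$. For a $Z$-bimodule $B$, put $\E=R\ot_ZB$ and
\[
\E^\mu=\{u\in\K\ot_ZB: uz=t_\mu(z)u\text{ for all }z\in Z\}.
\]
The group $W$ acts through the left tensor factor, and $w\E^\mu=\E^{w\mu}$. Let $\gr_\mu$ be the image of the projection $\E\cap\bigoplus_{\mu'\ge\mu}\E^{\mu'}\to\E^\mu$.

\begin{defn}\label{def:pure}
A graded $Z$-bimodule $B$, free of finite rank on the left, is \emph{pure} if the following hold.
\begin{itemize}
\item[(P1)] For every height one prime $\pp$ which is not a wall, $\E_\pp=\bigoplus_\mu(\E_\pp\cap\E^\mu)$.
\item[(P2)] For each $\mu$ there are a finite free $\kk$-module $V_\mu$, placed in degree $N\mu$, and a degree zero embedding $\gr_\mu\to L_\mu\ot V_\mu$ which is an isomorphism at all primes of height at most two.
\end{itemize}
\end{defn}

\section{Verma modules and calculations with Whittaker coinvariants}

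We adapt the generators of the quantum group to the variables $x_i,y_i$, and then carry out the two rank one calculations on which the paper rests.

\subsection{A change of generators}

Let $U=U_q(\g)$ over $\F$ have the usual generators $E_i',F_i',K_\lambda$ ($\lambda\in P$), with
\[
\Delta E_i'=E_i'\ot K_{-\al_i}+1\ot E_i',\qquad \Delta F_i'=F_i'\ot1+K_{\al_i}\ot F_i'.
\]
Let $\Rep_\kk$ be the category of $P$-graded modules of type $1$ for Lusztig's divided power form over $\kk$, of finite rank and with free weight spaces. We use the following standard facts, valid over any field where $q$ is not a root of unity; see \cite[Ch.~4--8]{Ja}, \cite[1.2.15, 23.3, 39.3.7]{Lu} and \cite{VY}.
\begin{itemize}
\item[(F1)] $U^\pm$ are presented by the Serre relations. An element of $U^-$ of nonzero weight which is killed by all of Lusztig's left skew derivations, or by all the right ones, is zero.
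\item[(F2)] The embedding of the Verma module of highest weight $w\cdot\lambda$ into that of dominant highest weight $\lambda$, obtained by composing simple embeddings along a reduced word for $w$, does not depend on the word.
\item[(F3)] For each $W$-orbit $O\subset P$ there is a central element which acts on every highest weight vector as $\sum_{\lambda\in O}q^{2(\lambda,\rho)}K_{2\lambda}$ does.
\item[(F4)] Given $\mu$ and $\gamma$, some finite-dimensional module has a vector of weight $\mu$ whose annihilator in $U^+_\gamma$ is zero.
\end{itemize}

Following \cite{Se}, put
\[
E_i=p_i^{-1}E_i'K_{\ep_i-\al_i},\qquad F_i=F_i'K_{\ep_i},\qquad \sx_i=K_{2\ep_i},\qquad \sy_i=K_{2\ep_i-2\al_i}.
\]
We conjugate the action on a tensor product by the scalar $q^{(N\mu,\mu')}$ on $V_\mu\ot V'_{\mu'}$. This is a bicharacter, so it does not change the monoidal category up to equivalence. From \eqref{eq:euler} we obtain
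\begin{gather}
[E_i,F_j]=\delta_{ij}\frac{\sx_i-\sy_i}{p_i-1},\label{eq:EF}\\
\Delta E_i=E_i\ot\sy_i+1\ot E_i,\qquad \Delta F_i=F_i\ot1+\sx_i\ot F_i.\label{eq:coprod}
\end{gather}
For $i\ne j$ and $n=1-\langle\al_j,\al_i^\vee\rangle$, the Serre relation for the $F_i$ becomes
\[
\sum_k(-1)^k\genfrac[]{0pt}{}{n}{k}_{q_i}q_i^{\pm k(n-1)}F_i^kF_jF_i^{n-k}=0,\qquad q_i=q^{(\al_i,\al_i)/2}.
\]
The coefficients sum to zero. So the algebra $\mathbf U^-$ generated by the $F_i$ has a character
\[
F_i\mapsto c_i:=q^{-2(\rho,\ep_i)}/(1-p_i^{-1}).
\]
Write $(n)_i=1+p_i+\dots+p_i^{n-1}$, $F_i^{(n)}=F_i^n/(n)_i!$ and $E_i^{(n)}=E_i^n/(n)_i!$. On each weight space these are Lusztig's divided powers up to units.

\subsection{Deformed Verma modules}

Let $\mathcal O$ be a commutative algebra over $\F\ot S$. By a \emph{module over $\mathcal O$} we mean a $P$-graded $\mathcal O$-module with $\mathcal O$-linear operators $E_i,F_i$ of weights $\pm\al_i$, satisfying \eqref{eq:EF} and the Serre relations, where $\sx_i,\sy_i$ act on weight $\mu$ by $t_\mu x_i,t_\mu y_i$. If $M$ is such a module and $V\in\Rep_\kk$, then so is $M\ot V$, by \eqref{eq:coprod}. Over $\F[X_\Q]$ these are ordinary $U$-modules: let $K_\lambda$ act on weight $\mu$ by $q^{(\lambda,\mu)}e^{(0,\lambda/2)}$, and divide $E_i$ by $e^{(\ep_i,0)}$.

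Let $M(\mu)$ be the Verma module generated by a vector $\one$ of weight $\mu-\rho$. The module $M(\mu)\ot V$ is free over $\mathcal O\ot\mathbf U^-$ on $\one\ot V$. The submodules generated by the $\one\ot V_{\ge\lambda}$ filter it with subquotients $M(\mu+\lambda)\ot V_\lambda$. It is obtained from $M(0)\ot V$ by twisting scalars by $t_\mu$.

We always place $V_\lambda$ in degree $N\lambda$. On Verma modules we give $F_i$ degree $0$ and $E_i$ degree $\ep_i$. Then \eqref{eq:EF} and \eqref{eq:coprod} are homogeneous, and so is everything constructed from them.

\begin{lemma}\label{lem:split}
Let $M=M(\mu)\ot V$.
\begin{enumerate}
\item Over $\K$, and over $R_{\xi_j}$, the module $M$ is a direct sum of Verma modules.
\item Let $z\in Z$ act on each summand $M(\lambda)$ over $\K$ by $t_\lambda z$. This action preserves the $\F[X]$-form of $M$. After specialization to any field over $\F[X]$, it commutes with all homomorphisms between such modules.
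\item At a horizontal prime which is not a wall, $M$ is a direct sum of Verma modules. At a wall, it is a direct sum of blocks indexed by linkage classes.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) When all $y_i=0$, each $E_i$ acts on the weight spaces of $M(\lambda)$ as a unit times a skew derivation. By (F1), the pairing of $\mathbf U^+_\beta$ with the weight space of $M(\lambda)$ at depth $\beta$ is then nondegenerate, where $\mathbf U^+$ is generated by the $E_i$. So its determinant is a unit in $R_{\xi_j}$ and in $\K$. In an extension of $M(\lambda-\beta)$ by $M(\lambda)$, with $\beta>0$, we can therefore choose a lift $u$ of the generator with $\mathbf U^+_\beta u=0$. By nondegeneracy again, $E_iu=0$ for all $i$. All other extensions of Verma modules split for reasons of weight.

(2) By (F3), over $\F[X_\Q]$ the operator $z$ is given by a central element. This ring is faithfully flat over $\F[X]$.

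(3) We may assume that the weights of $V$ lie in one coset of $Q$. The image of $R_\pp\ot Z$ in $\prod_\lambda R_\pp$ contains the idempotents of the linkage classes. Apply Lemma \ref{lem:link}.
\end{proof}

\subsection{Calculations}

Define the Whittaker coinvariants $\V(M)=M/\sum_i(F_i-c_i)M$. We identify
\[
\V(M(\mu)\ot V)=\mathcal O\ot V
\]
through $v\mapsto[\one\ot v]$. Put
\begin{equation}\label{eq:Sigma}
\Sigma_i=\sum_{n\ge0}\ \prod_{j=0}^{n-1}(p_i^jy_i-x_i)\,F_i^{(n)}\ \in\ \kk[x_i,y_i]\ot\End V.
\end{equation}
By the $q$-binomial theorem, $\Sigma_i=\exp_i(-x_iF_i)\exp_i(-y_iF_i)^{-1}$, where $\exp_i(u)=\sum u^n/(n)_i!$. Hence $s_i(\Sigma_i)=\Sigma_i^{-1}$. Here and below, $w(\cdot)$ and $t_\mu(\cdot)$ act on coefficients only.

\begin{lemma}\label{lem:iota}
Let $k\ge1$, and work over a field in which $t_\mu(e^{\al_i})=p_i^k$. Then $t_{\mu-k\al_i}=t_\mu s_i$ as maps from $\F[X]$ to this field. There is a homomorphism $\iota\colon M(\mu-k\al_i)\to M(\mu)$ with $\iota(\one)=F_i^k\one$, and
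\[
\V(\iota\ot V)=c_i^k\,t_\mu(\Sigma_i).
\]
\end{lemma}

\begin{proof}
The first claim is immediate. For a weight vector $u$, relation \eqref{eq:EF} gives
\begin{equation}\label{eq:EFn}
E_iF_i^nu=F_i^nE_iu+\frac{(n)_i}{p_i-1}F_i^{n-1}(p_i^{1-n}\sx_i-\sy_i)u,
\end{equation}
so $F_i^k\one$ is singular. By twisting we may take $\mu=0$. From \eqref{eq:coprod} we have $[F_iu\ot v]=c_i[u\ot v]-[\sx_iu\ot F_iv]$. Therefore
\[
[F_i^k\one\ot v]=c_i^k\prod_{j=0}^{k-1}\bigl(1-(1-p_i^{-1})p_i^{-j}x_iF_i\bigr)v.
\]
By the $q$-binomial theorem, this product is \eqref{eq:Sigma} at $y_i=p_i^{-k}x_i$.
\end{proof}

By Lemma \ref{lem:split}(2), $Z$ acts on $\V(M(0)\ot V)=\F[X]\ot V$. We call this the \emph{right action}. It is upper triangular, meaning that it sends $V_\mu$ into $\F[X]\ot V_{\ge\mu}$, and its diagonal entries are the $t_\mu z$. So there is a unique upper unitriangular matrix $\Theta$ over $\K$ such that $\K\,\Theta V_\mu$ is the $t_\mu$-eigenspace. Concretely, $\Theta v=[\sigma(v)]$, where $\sigma(v)$ is the singular vector congruent to $\one\ot v$ modulo the images of the $F_i$.

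\begin{lemma}\label{lem:W}
The operators $s_i\star u=\Sigma_i\,s_i(u)$ define an action of $W$ on $\K\ot V$ commuting with the right action.
\end{lemma}

\begin{proof}
They are involutions. Consider the $\overline\F$-points of the torus at which every $e^{\al_i}$ is a positive power of $p_i$. These points are Zariski dense. At such a point, Lemma \ref{lem:iota} identifies $\Sigma_{i_1}\,s_{i_1}(\Sigma_{i_2})\cdots$, up to a scalar, with the map induced by the chain of Verma embeddings along the reduced word $(i_1,i_2,\dots)$. By (F2), the two sides of a braid relation are proportional. Both are unitriangular, so they are equal.

Let $C$ be the matrix of $z\in Z$. By Lemmas \ref{lem:split}(2) and \ref{lem:iota}, $C\Sigma_i=\Sigma_is_i(C)$ on the wall $e^{\al_i}=p_i^k$ for each $k\ge1$. So this holds identically.
\end{proof}

Define matrices $\Sigma_w$ and $A_w$ by $w\star v=\Sigma_wv$ and $w\star\Theta v=\Theta A_wv$, and put $A_i=A_{s_i}$. Then $A_w$ sends $V_\mu$ to $\K\ot V_{w\mu}$, and
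\begin{equation}\label{eq:gauss}
\Sigma_{w_0}A_{w_0}^{-1}=\Theta\cdot\bigl(A_{w_0}\,w_0(\Theta)^{-1}A_{w_0}^{-1}\bigr).
\end{equation}
This is a \emph{Gauss factorization}: an upper unitriangular matrix times a lower unitriangular one. By elimination, the entries of the two factors in any such product are polynomials over $\Z$ in the entries of the product.

By an \emph{$i$-fraction of degree $k$} we mean a homogeneous element of $\kk[x_i,y_i]$ divided by a product of forms $y_i-p_i^mx_i$, of total degree $k$.

\begin{lemma}\label{lem:rank1}
Let $\Theta_i$ be the part of $\Theta$ which changes weights by multiples of $\al_i$. For $v\in V_\mu$,
\begin{equation}\label{eq:Theta}
\Theta_iv=\sum_{n\ge0}\frac{E_i^{(n)}v}{\prod_{j=1}^nt_\mu(p_i^{-j}y_i-x_i)},\qquad\text{and}\qquad A_i=\Theta_i^{-1}\,\Sigma_i\,s_i(\Theta_i).
\end{equation}
The entries of $A_i|_{V_\mu}$ and of its inverse are $i$-fractions of degrees $\mu_i$ and $-\mu_i$.
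\end{lemma}

\begin{proof}
Work modulo the submodule generated by the $\one\ot V_\lambda$ with $\lambda\ge\mu$ and $\lambda\notin\mu+\Z\al_i$. There $\sigma(v)=\sum_nF_i^n(\one\ot v_n)$, with $v_n$ of weight $\mu+n\al_i$, and $\Theta_iv=\sum c_i^nv_n$. By \eqref{eq:EFn}, the equation $E_i\sigma(v)=0$ reads
\[
(n)_i\,t_\mu(p_i^{-n}y_i-x_i)\,c_iv_n=E_iv_{n-1}.
\]
This gives the first formula. For the second, take the part of $\Theta A_i=\Sigma_is_i(\Theta)$ which changes weights by multiples of $\al_i$. The last claim follows, using $A_is_i(A_i)=1$.
\end{proof}

\section{The quantum Satake functor}

We define the functor, show that its values are pure, and prove fullness and faithfulness. Monoidality and essential surjectivity are postponed to \S\ref{sec:mon} and \S\ref{sec:surj}. Theorem \ref{thm:main} collects the results.

\subsection{The functor $\GS$}

\begin{lemma}\label{lem:poles}
The matrices $\Theta^{\pm1}$ are regular at every height one prime of $S$ which is not a wall. The right action preserves $S\ot V$.
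\end{lemma}

\begin{proof}
At boundary and horizontal primes, use Lemma \ref{lem:split}. At a vertical prime, $\Sigma_{w_0}$ and $A_{w_0}^{\pm1}$ are regular by \eqref{eq:Sigma} and Lemma \ref{lem:rank1}, so $\Theta$ is regular by \eqref{eq:gauss}. The right action is thus regular away from the walls. It is regular at the walls by Lemma \ref{lem:split}(2), and $S$ is normal.
\end{proof}

\begin{defn}
Let $\GS(V)=B_V=\{b\in S\ot V: w\star b=b\text{ for all }w\in W\}$. The ring $Z$ acts on the left by multiplication, and on the right by the right action.
\end{defn}

\begin{lemma}\label{lem:free}
As a graded left $Z$-module, $B_V\cong Z\ot V$. Moreover $S\ot_ZB_V=S\ot V$.
\end{lemma}

\begin{proof}
It suffices to find, for each $v\in V_\mu$, a homogeneous element of $B_V$ equal to $v$ plus terms of lower weight.

Since $\Sigma_i\equiv1$ modulo $x_i-y_i$, the Demazure operators
\[
\partial_iu=u+y_i\frac{u-s_i\star u}{x_i-y_i}
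\]
preserve $\kk[X]\ot V$. They satisfy the braid relations, and $\partial_{w_0}$ has invariant image; these are identities in the skew group ring $\K\rtimes W$ \cite{De}. So $b=\partial_{w_0}v$ is invariant, homogeneous, and equal to $v$ plus lower terms.

We now correct $b$ so that it lies in $S\ot V$. Fix a weight basis, and take a basis vector $v'$ of maximal weight whose coefficient $f$ in $b$ is not in $S$. From $s_i(b)=\Sigma_i^{-1}b$ we get $s_if-f\in S$ for all $i$. The set of exponents $(d,\lambda)$ with $\lambda\not\le d$ is stable under raising $\lambda$. So the coefficient in $f$ of such an exponent equals the coefficient of its dominant conjugate. Hence $f-f'\in S$ for some homogeneous $f'\in\kk[X]^W$. Replace $b$ by $b-f'\partial_{w_0}v'$, and continue downwards.
\end{proof}

\subsection{Purity}

In this subsection $\E=R\ot_ZB_V$, so that $\E^\mu=\K\,\Theta V_\mu$.

\begin{lemma}\label{lem:bdry}
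The function $\ell$ of \eqref{eq:ell} exists, and for every $\xi\in\Xi$,
\[
\E_\xi=\bigoplus_\mu\{f\in\K:\xi(f)\ge\ell(\mu,\xi)\}\cdot\Theta V_\mu.
\]
\end{lemma}

\begin{proof}
For $\xi=\xi_j$ the formula holds with $\ell=0$, by Lemmas \ref{lem:poles} and \ref{lem:free}. An $i$-fraction of degree $k$ has valuation at least $k\,m_i(\xi)$. By Lemma \ref{lem:rank1}, $A_i|_{V_\mu}$ is therefore a scalar of valuation $\mu_im_i(\xi)$ times a matrix invertible over $R_\xi$. Note that $m_i(s_i\xi)=m_i(\xi)$ and $\E_{s_i\xi}=s_i\star\E_\xi$. So the formula passes from $\xi$ to $s_i\xi$, with exponents related by \eqref{eq:ell}.

The exponents computed along a word from $\xi_j$ to $\xi$ are additive in $\mu$ and independent of $V$. They are independent of the word, because they describe $\E_\xi$ and each $\mu$ is a weight of some $V$.
\end{proof}

\begin{lemma}\label{lem:pure}
The bimodule $B_V$ is pure.
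\end{lemma}

\begin{proof}
Lemmas \ref{lem:poles} and \ref{lem:bdry} give (P1). Whenever $\E_\qq=R_\qq\ot V$, triangularity gives $(\gr_\mu)_\qq=R_\qq\,\Theta V_\mu$. This applies to all primes of $\kk[X]$. Together with Lemma \ref{lem:bdry}, it shows that the reflexive hull of $\gr_\mu$ is $L_\mu\,\Theta V_\mu$. It remains to show that $\gr_\mu$ is reflexive at each height two prime $\qq$ containing a boundary prime.

If $\qq$ contains no wall, the weight projectors preserve $\E_\qq$, since they do so at each height one prime in $\qq$. Then $(\gr_\mu)_\qq$ is a summand of a free module.

Otherwise take $\al>0$ and $w,i,j$ as in Lemma \ref{lem:ht2}(2). For the same reason, $\E_\qq$ is the direct sum of its parts on the strings $\mu+\Z\al$. The element $w$ preserves the order on each string, so it carries $(\gr_\mu)_\qq$ to $(\gr_{w\mu})_{w\qq}$. Now $\E$ agrees with $R\ot V$ at $\xi_j$. It also does at $s_i\xi_j$, because $\Sigma_i^{\pm1}$ has entries in $s_iS$. Thus $\E_{w\qq}=R_{w\qq}\ot V$, and $(\gr_{w\mu})_{w\qq}$ is free.
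\end{proof}

\subsection{Fullness and faithfulness}\label{sec:full}

We treat $\GS$ together with its specializations. Let $\kk'$ be any domain over $\kk$, in which $q$ may have finite order. Let $I\subset\{1,\dots,r\}$ be nonempty. Write $S'$, $Z'$, $B_V'$ for the result of extending scalars to $\kk'$ and setting $a_j=1$ for $j\notin I$. This is compatible with tensor products, since $a_j$ acts in the same way on both sides of $B_V$. We grade by the sum of the coefficients in $d$ of the $\al_j$ with $j\in I$.

Since $S=\kk[e^{\pm(\varpi_i,\varpi_i)}][a_1,\dots,a_r]$, the ring $S'$ is a domain, and the valuations in $W\xi_j$ for $j\in I$ are defined on it. The ring $Z'$ is a positively graded polynomial ring in $r+|I|$ variables. The equations of the walls stay nonzero, so $\Theta$ and the weight decomposition specialize. Also $x_i,y_i$ stay algebraically independent, because $\ep_i$ and $\al_i$ are linearly independent when $r>1$.

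Call a bimodule map \emph{admissible} if it respects the weight decompositions. This is automatic when $q$ has infinite order in $\kk'$, because the $t_\mu|_{Z'}$ are then distinct.

\begin{lemma}\label{lem:full}
There are no nonzero admissible maps $B'_V\to B'_{V'}$ of negative degree. Those of degree zero are exactly the $1\ot\varphi$, where $\varphi\colon\kk'\ot V\to\kk'\ot V'$ is a homomorphism of modules for the divided power form.
\end{lemma}

\begin{proof}
A homomorphism $\varphi$ intertwines the $\Sigma_i$, and the $A_i$ by \eqref{eq:Theta}. So it intertwines the products \eqref{eq:gauss}, which we write as $\Theta\Theta_-$ and $\Theta'\Theta'_-$. Then $\Theta'^{-1}\varphi\Theta=\Theta'_-\varphi\Theta_-^{-1}$ is both upper and lower triangular, and so it equals $\varphi$. Thus $1\ot\varphi$ is an admissible bimodule map.

Conversely, a homogeneous admissible map gives a matrix $\Phi$ over $S'$ such that $\varphi=\Theta'^{-1}\Phi\Theta$ preserves weights. The entries of $\varphi$ are entries of the diagonal blocks of $\Phi$, so they lie in $S'$. Equivariance says that $\varphi A_i=A_i's_i(\varphi)$. By the valuation estimate in Lemma \ref{lem:bdry}, if $\varphi$ is regular at $\xi$ then it is regular at $s_i\xi$. So its entries lie in $\bigcap_wwS'$. Every monomial of this ring other than $1$ has positive degree, as one sees from its orbit sum. Hence $\varphi=0$ in negative degree, and $\varphi$ is constant in degree zero.

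In the latter case, consider the part of $\Phi$ raising weights by $k\al_i$, where $k\ge1$. It is the corresponding part of $\Theta_i'\varphi\Theta_i^{-1}$, so its entries are $i$-fractions of degree $-k$. They are also Laurent polynomials. The denominators are prime to $x_i$ and $y_i$, so these entries are polynomials of negative degree, and vanish. Thus $\varphi$ intertwines $\Theta_i$, and so it intertwines all $E_i^{(n)}$. It also intertwines $A_i$. By \eqref{eq:Theta} it intertwines $\Sigma_i$, and so all $F_i^{(n)}$. Therefore $\varphi$ is a homomorphism, and $\Phi=1\ot\varphi$ by the first paragraph.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\g$ be any simple Lie algebra. Let $\kk$ be a noetherian normal domain over $\Z[q^{\pm1/D}]$ in which $q$ has infinite order.
\begin{enumerate}
\item $\GS\colon V\mapsto B_V$ is a monoidal functor from $\Rep_\kk$ to graded $Z$-bimodules.
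\item $\GS$ is a degree zero equivalence onto the pure bimodules. That is,
\[
\Hom_{\Rep_\kk}(V,V')\xrightarrow{\ \sim\ }\Hom^0(B_V,B_{V'}),
\]
all other nonzero homogeneous maps have degree of positive height, and a graded bimodule is isomorphic to some $B_V$ if and only if it is pure.
\item Every specialization as in \S\ref{sec:full} is monoidal, is fully faithful onto the admissible maps of degree zero, and has no admissible maps of negative degree. Here $q$ and the characteristic are arbitrary.
\item If $V$ is minuscule with lowest weight $\mu$, then $B_V\cong L_\mu^{W_\mu}\ot V_\mu$, with $z\in Z$ acting on the right by $t_\mu z$.
\item For $\g=\mathfrak{sl}_n$ over $\Q(q^{1/D})$, the specialization with $I=\{n-1\}$ gives a degree zero equivalence from $\Rep_q^\Omega$ to the maximally singular Soergel bimodules of \cite{ET}.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is proved in \S\ref{sec:mon}. Parts (2) and (3) follow from it, Lemmas \ref{lem:pure} and \ref{lem:full}, and \S\ref{sec:surj}. Parts (4) and (5) are proved in \S\ref{sec:supp}.
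\end{proof}

\section{Checking monoidality}\label{sec:mon}

Fix $V,V'\in\Rep_\kk$. We define the comparison map over $\K$, and then check it at each height one prime of $S$.

\subsection{The comparison map}

For $M=M(\mu)$ over any base, Lemma \ref{lem:free} gives an isomorphism
\[
\Gamma_M\colon\V(M)\ot_ZB_{V'}\to\V(M\ot V'),\qquad[\one]\ot b'\mapsto t_\mu(b'),
\]
which respects the right actions. Extend it additively to direct sums of Verma modules. By Lemma \ref{lem:split} it is then defined for $M=M(0)\ot V$ over $\K$. This gives a degree zero isomorphism
\[
\Gamma\colon\K\ot_Z(B_V\ot_ZB_{V'})\to\K\ot V\ot V',
\]
natural in $V$ and $V'$, and evidently unital. By construction, for any sum of Verma modules $M$, applying the comparison first for $V$ and then for $V'$ agrees with applying $\Gamma$ and then the comparison for $V\ot V'$. Indeed, for $M=M(\mu)$ this is the definition of $\Gamma$ twisted by $t_\mu$. This is the associativity axiom.

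It remains to show that $\Gamma$ is $W$-equivariant and identifies the two natural $S$-lattices. Taking invariants then gives $B_V\ot_ZB_{V'}\cong B_{V\ot V'}$. The lattices agree wherever $M(0)\ot V$ is a sum of Verma modules, so only walls and vertical primes need attention.

\subsection{Equivariance}

\begin{lemma}\label{lem:nat}
Over the residue field of an $\al_i$-wall, $\Gamma_M$ is natural for all homomorphisms between direct sums of Verma modules.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:link}, a homomorphism between Verma modules is a scalar or a multiple of the map $\iota$ of Lemma \ref{lem:iota}. Naturality for $\iota$ says that $t_\mu(\Sigma_i\,s_i(b'))=t_\mu(b')$. This holds because $b'$ is invariant.
\end{proof}

For large $k$, no two weights of $V$ are linked at the wall $e^{\al_i}=p_i^k$, and neither are their translates by $-k\al_i$. So Lemma \ref{lem:nat} applies to $\iota\ot V\colon M(-k\al_i)\ot V\to M(0)\ot V$. For $b\in B_V$ and $b'\in B_{V'}$, it says that
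\[
\Sigma_i\,s_i\bigl(\Gamma(b\ot b')\bigr)=\Gamma(b\ot b')
\]
on this wall. There are infinitely many such walls, so the identity holds over $\K$.

\subsection{Walls}

By equivariance it is enough to treat an $\al_i$-wall $H$, with residue field $\kappa$. A block $M$ of $M(0)\ot V$ over $R_H$ is a sum of Verma modules, or an extension
\[
0\to M'\to M\to M''\to0,
\]
where $M'$ and $M''$ are sums of copies of $M(\mu')$ and $M(\mu'')$ for linked weights $\mu'>\mu''$. Choose $z$ such that $h=t_{\mu'}z-t_{\mu''}z$ is a uniformizer. Then $z-t_{\mu''}z$ maps $M$ to $M'$ and acts on $M'$ by $h$. So it induces a homomorphism $\phi\colon M''_\kappa\to M'_\kappa$, and we get an exact sequence
\[
0\to M\to M'\oplus M''\xrightarrow{(1,-\phi)}M'_\kappa\to0.
\]
Both $\V(-)\ot_ZB_{V'}$ and $\V(-\ot V')$ preserve its exactness. Indeed they are right exact, their values on $M$ are torsion free, and the first arrow is invertible over $\K$. By Lemma \ref{lem:nat}, the comparison maps identify the two resulting surjections. Hence they identify the kernels.

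\subsection{Vertical primes}

At a vertical prime, the source lattice has basis $\Theta v\ot\Theta v'$ and the target lattice has basis $\Theta(v\ot v')$. Let $J$ be the matrix of $\Gamma$ in these bases. Then $J(v\ot v')$ is the class of $\sigma(v)\ot v'$ modulo the images of the $F_i$. Modulo these images, $F_iu\ot v'\equiv-\sx_iu\ot F_iv'$. So $J$ is upper unitriangular with respect to the weight of the first factor.

Let $A''$ be the matrix of $w_0$ on the source. It applies $w_0$ to the weights of both factors, and it is invertible at our prime by Lemma \ref{lem:rank1}. Equivariance gives
\[
A_{w_0}A''^{-1}=J\cdot\bigl(A''\,w_0(J)^{-1}A''^{-1}\bigr).
\]
This is a Gauss factorization of a regular matrix. So $J^{\pm1}$ is regular, and Theorem \ref{thm:main}(1) is proved.

\section{Checking essential surjectivity}\label{sec:surj}

Let $B$ be pure, and put $V=\bigoplus V_\mu$. We use (P2) to identify $\E^\mu$ with $\K\ot V_\mu$, and write $u_\mu$ for the components of $u\in\K\ot_ZB$. We shall make $V$ into a representation with $B\cong B_V$. Until \S\ref{sec:integral} we assume that $\kk=\F$.

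\subsection{Gluing maps}

Let $\mu'=\mu+k\al$ with $\al>0$ and $k\ge1$. Let $H=H(\mu,\mu')$, with equation $h=1-p_\al^kt_\mu(e^\al)$. By Lemma \ref{lem:link}, the weights $\mu,\mu'$ give a direct summand of $\E_H$, which is stable under $h$ times each weight projector. By (P2), its projection to $\E^\mu$ is $R_H\ot V_\mu$, and its intersection with $\E^{\mu'}$ is $R_H\ot V_{\mu'}$. So it has the form
\begin{equation}\label{eq:block}
\{(u_\mu,u_{\mu'}): u_\mu\text{ and }hu_{\mu'}\text{ are regular at }H,\quad hu_{\mu'}\equiv G_{\mu,\mu'}u_\mu\}
\end{equation}
for a unique matrix $G_{\mu,\mu'}$ over the residue field of $H$. We call it a \emph{gluing map}. Since $\E$ is graded, its entries are homogeneous of degree $-kN\al$. By (P1) and (P2), the gluing maps determine $\E$ at every height one prime, and hence determine $\E$.

For a bimodule in the image of $\GS$, taking residues in \eqref{eq:Theta} gives
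\begin{equation}\label{eq:G}
G_{\mu,\mu+k\al_i}=c(\mu,i,k)\,x_i^{-k}E_i^k,
\end{equation}
with constants $c(\mu,i,k)\in\F^\times$ independent of the representation.

The following procedure will be used twice. Fix a graded subspace $V^\flat\subset V$ and a height two prime $\qq$. Let $u\in\E_\qq$ be supported on weights $\ge\mu$, and let $\bar u_\lambda$ be the class of $u_\lambda$ modulo $V^\flat$. Say that $\bar u_\lambda$ has a \emph{pole} at a height one prime $\pp\subset\qq$ if it is not in $(L_\lambda)_\pp\ot V/V^\flat$. By (P1) and \eqref{eq:block}, this happens only when
\[
\pp=H(\lambda',\lambda),\qquad \mu\le\lambda'<\lambda,\qquad G_{\lambda',\lambda}u_{\lambda'}\not\equiv0\pmod{V^\flat}.
\]
If $\bar u_\lambda$ has no pole, then (P2) lets us make it zero by subtracting an element of $\E_\qq$ supported on weights $\ge\lambda$. We call this \emph{clearing} $\lambda$.

\begin{lemma}\label{lem:glue}
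There are unique operators $E_i$ on $V$, of weight $\al_i$, such that \eqref{eq:G} holds. Every gluing map preserves every graded subspace of $V$ which is stable under all $E_i$.
\end{lemma}

\begin{proof}
Let $\mu'=\mu+k\al$ as above, $G=G_{\mu,\mu'}$, and $v\in V^\flat_\mu$. Suppose that $V^\flat$ is preserved by all gluing maps within the interval $[\mu,\mu']$ other than $G$. Let $g$ be a coordinate of $Gv$ modulo $V^\flat$. We claim that $g=0$, unless $k\al$ is a simple root $\al_i$, in which case $g\in\F x_i^{-1}$.

Let $\qq\supset H$ have height two, and let $f\in(L_\mu)_\qq$. By (P2), lift $fv$ to $u\in\E_\qq$ supported on weights $\ge\mu$. Clear the weights strictly between $\mu$ and $\mu'$ in increasing order. Then $\bar u_{\mu'}$ has no pole other than $H$, and $h\bar u_{\mu'}\equiv fGv$ on $H$. We use three kinds of $\qq$.
\begin{itemize}
\item The primes of $\F[X]$ show that $g$ is regular in codimension one on the torus $H$. So it is a Laurent polynomial there, of degree $-kN\al$.
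\item The intersections of $H$ with the boundary primes $\xi$ satisfying $\xi(\al)=0$ show that every exponent $\chi$ of $g$ has $\xi(\chi)\ge k\,\ell(\al,\xi)$. By Lemma \ref{lem:liouville}, either $g=0$, or $\al=\al_i$ and $g\in\F x_i^{-k}$.
\item At $\qq_i$, the wall $H$ has equation $y_ih$. So $y_ig$ is regular on $H$ at $\qq_i$, which forces $g=0$ if $k\ge2$.
\end{itemize}
This proves the claim.

For $k\al=\al_i$ and $V^\flat=V_\mu$ the hypothesis is empty. So we can define $E_i$ by \eqref{eq:G} with $k=1$. The second assertion of the lemma follows from the claim, by induction on the height of $\mu'-\mu$.

For general $k$, choose a representation $V'$ and $v'\in V'_\mu$ with $E_i^kv'\ne0$. Apply the second assertion to the pure bimodule $B\oplus B_{V'}$ and the subspace generated by $(v,v')$. It shows that $(Gv,Gv')$ is a multiple of $(E_i^kv,E_i^kv')$. The second coordinate shows that the multiple is the one in \eqref{eq:G}.
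\end{proof}

\subsection{The relations}

\begin{lemma}\label{lem:serre}
The $E_i$ satisfy the Serre relations of $\mathbf U^+$.
\end{lemma}

\begin{proof}
Let $i\ne j$, $n=1-\langle\al_j,\al_i^\vee\rangle$ and $v\in V_\mu$. Let $V^\flat$ be the subspace generated by $E_iv$ under all the $E_k$. We first show that $E_i^nE_jv\in V^\flat$.

Let $h_i,h_j$ be the equations of $H(\mu,\mu+\al_i)$ and $H(\mu,\mu+\al_j)$, and let $\qq$ be the prime of $\F[X]$ which they generate. Put $\lambda_1=\mu+\al_j$ and $\lambda_2=\lambda_1+n\al_i$, and consider only weights in $[\mu,\lambda_2]$. For $\beta$ in the span of $\al_i$ and $\al_j$, the wall $H(\mu,\mu+k\beta)$ lies in $\qq$ exactly when $k=\langle\rho,\beta^\vee\rangle$. So the walls in $\qq$ link $\mu$ only to $\mu+\al_i$ and to $\lambda_1$. Similarly they link $\lambda_1$ to just one higher weight, namely $\lambda_2$, along $h_i=0$.

Lift $v$ to $u\in\E_\qq$ supported on weights $\ge\mu$. Since $E_iv\in V^\flat$, we can clear all weights of the interval except $\mu,\lambda_1,\lambda_2$. Then $\bar u_{\lambda_1}=r_1/h_j$ and $\bar u_{\lambda_2}=r_2/h_i$, with $r_1,r_2$ regular at $\qq$. Up to units, \eqref{eq:G} gives
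\[
r_1\equiv E_jv\pmod{h_j},\qquad h_jr_2\equiv E_i^nr_1\pmod{h_i}.
\]
Reducing modulo $\qq$ gives $E_i^nE_jv\in V^\flat$.

Now apply this to $(v,v')$ and $B\oplus B_{V'}$, where $v'\in V'_\mu$ is given by (F4) for $\gamma=n\al_i+\al_j$. We get a noncommutative polynomial $\Psi$ such that $E_i^nE_j-\Psi E_i$ has weight $\gamma$ and kills both $v$ and $v'$. This element of the free algebra is nonzero, and it vanishes in $\mathbf U^+$ because it kills $v'$. By (F1) it is a nonzero multiple of the Serre element.
\end{proof}

\begin{lemma}
The $E_i$ extend to an action of $U$ on $V$.
\end{lemma}

\begin{proof}
Let $\mu_i=-k<0$. We first show that $E_i^k\colon V_\mu\to V_{s_i\mu}$ is bijective. The wall $H=H(\mu,s_i\mu)$ is $x_i=y_i$, so $s_i$ acts trivially on $\E_H/H\E_H$. If $E_i^kv=0$, then $v\in\E_H$ by \eqref{eq:block}, and $v-s_iv\in H\E_H$. The $\mu$-component of this element is the constant vector $v$, which must therefore be zero. The two weight spaces have equal dimension because $s_i\E^\mu=\E^{s_i\mu}$.

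Return to the generators $E_i'$. By the bijectivity just shown, there is an operator $F_i'$ of weight $-\al_i$ completing $E_i'$ to an action of $U_{q_i}(\mathfrak{sl}_2)$. For its adjoint action on $\End V$, the vector $E_j'$ has weight $1-n$, and it is killed by $(\ad E_i')^n$ by Lemma \ref{lem:serre}. In a finite-dimensional module such a vector is a lowest weight vector. Hence $[F_i',E_j']=0$ for all $i\ne j$. Exchanging the roles of $E'$ and $F'$ and reading this argument backwards gives the Serre relations for the $F_i'$.
\end{proof}

\subsection{Identifying the bimodule}

Apply Lemma \ref{lem:glue} to $B\oplus B_V$ and the diagonal subspace of $V\oplus V$. It shows that $B$ and $B_V$ have the same gluing maps. So $v\mapsto\Theta v$ identifies $R\ot_ZB$ with $R\ot_ZB_V$, compatibly with the right actions.

This module now carries two actions of $s_i$. Their composite $C$ is an $R$-linear automorphism of degree zero which preserves weights. It preserves the reflexive hull $L_\mu\ot V_\mu$ of $\gr_\mu$, so its matrix is constant. Both actions of $s_i$ are trivial on $\F[X]\ot V$ modulo $x_i-y_i$, so $\Theta C\Theta^{-1}\equiv1$. The diagonal blocks of this matrix are those of $C$, so $C=1$. Taking $W$-invariants gives $B\cong B_V$.

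\subsection{Integral forms}\label{sec:integral}

Now let $\kk$ be general. We know that $\F\ot V$ is a $U$-module and that $\F\ot B\cong B_{\F\ot V}$. We show that $V$ is stable under divided powers. Since $\kk$ is normal, we may assume that it is a discrete valuation ring, with uniformizer $\pi$. By (P1) and (P2), $\E_{(\pi)}=\bigoplus R_{(\pi)}\ot V_\mu$.

Suppose that $E_i^{(j)}$ preserves $V$ for all $j<k$, and let $v\in V_\mu$. Let $f$ be the denominator of $E_i^{(k)}v$ in \eqref{eq:Theta}, and choose a height two prime $\qq$ of $\kk[X]$ containing $\pi$ and $f$. By (P2), lift $v$ to $u\in\E_\qq$ supported on weights $\ge\mu$. The components $u_\lambda$ are regular at $\pi$, and $\sum_\lambda\Theta u_\lambda\in R_\qq[\pi^{-1}]\ot V$. Take the part of weight $\mu+k\al_i$ and use the inductive hypothesis. We find that
\[
E_i^{(k)}v-fu'\ \text{ is regular at }\pi,\qquad\text{for some }u'\in R_\qq[\pi^{-1}]\ot V.
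\]
Suppose that $E_i^{(k)}v$ had a pole of exact order $m>0$ at $\pi$. Then $\pi^mu'\in R_\qq\ot V$, and $\pi^mE_i^{(k)}v\equiv f\pi^mu'\equiv0$ modulo $\qq$. This contradicts the choice of $m$.

So $\Theta_i$ is regular at $\pi$. So is $A_i$, because $W$ preserves $\E_{(\pi)}$. By \eqref{eq:Theta}, $\Sigma_i$ is regular at $\pi$, and the $F_i^{(k)}$ preserve $V$. Thus $V\in\Rep_\kk$.

Finally, $R\ot_ZB$ and $R\ot_ZB_V$ agree over $\F$ and at every vertical prime, so they are equal. Hence $B\cong B_V$, which completes the proof of Theorem \ref{thm:main}(2).

\section{Supplementary}\label{sec:supp}

\subsection{Minuscule representations}

Let $V$ be minuscule with lowest weight vector $v\in V_\mu$, and let $W_\mu$ be the stabilizer of $\mu$. Send $b\in B_V$ to its coefficient $f$ of $v$. The $\mu$-component of $b$ is $f\,\Theta v$, so $f\in L_\mu$. If $\mu_i=0$ then $A_iv=v$, so $f$ is $W_\mu$-invariant. The map is injective because
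\begin{equation}\label{eq:min}
b=\sum_{w\in W/W_\mu}w\star(f\,\Theta v).
\end{equation}

Conversely, take $f\in L_\mu^{W_\mu}$ and define $b$ by \eqref{eq:min}. We must show that $b\in\E_\pp$ for all height one primes $\pp$. By $W$-symmetry it is enough to consider, for each $\pp$, the summand of $\E_\pp$ involving $\mu$. If it involves no other weight, use (P2). Otherwise it involves $\mu$ and $s_\al\mu$, and $\pp$ is the wall $e^\al=1$. Choose $u$ in this summand with $u_\mu=f\,\Theta v$. Then $u-s_\al\star u\in\pp\E_\pp$, so its component $u_{s_\al\mu}-s_\al\star u_\mu$ lies in $\E_\pp$. Hence $u_\mu+s_\al\star u_\mu\in\E_\pp$, as required. This proves Theorem \ref{thm:main}(4).

Over a field, and outside types $G_2,F_4,E_8$, every simple representation is a summand of a tensor product of minuscule ones. In these cases the pure bimodules are exactly the summands of sums of tensor products of the bimodules $L_\mu^{W_\mu}\ot V_\mu$. These products are the analogues of the reverse Bott--Samelson bimodules of \cite[\S3.9]{ET}.

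\subsection{From the Vinberg monoid to matrices}

Let $\g=\mathfrak{sl}_n$, $\kk'=\Q(q^{1/D})$ and $I=\{n-1\}$. The $\ep_i$ are weights of the vector representation, and $y_i=a_ix_{i+1}$ for $i\le n-2$. Put $x_n=y_{n-1}$. Then
\[
R':=\bigcap_wwS'=\kk'[x_1,\dots,x_n],
\]
with the permutation action of $S_n$, and $Z'$ is the ring of symmetric polynomials. Rescale the grading so that $\deg x_i=2$. Then $V_\mu$ has degree $\langle\mu,2\rho^\vee\rangle$.

The valuations in $W\xi_{n-1}$ are the orders of vanishing along the coordinate hyperplanes. So $m_i$ and $\ell$ vanish on them. Let $V$ be the $k$-th fundamental representation, with lowest weight $\mu$. As above, the coefficient of the lowest weight vector embeds $B_V'$ in $R'^{W_\mu}(k(n-k))$. Both sides are graded free over $Z'$, with graded rank the balanced Gaussian binomial coefficient. So this embedding is an isomorphism.

Put $\zeta=q^{-2/n}$. Identify $R'$ with the polynomial ring of the deformed affine realization, our $x_i$ being $\zeta^{i-1}$ times the $i$-th variable of \cite[\S3.1]{ET}. Their rotation $\sigma$ satisfies $\sigma^kz=t_{-\varpi_k}z$ for $z\in Z'$, and it identifies $Z'$ with each maximal parabolic invariant ring $R^{\hat a}=\sigma^aZ'$. Their generating bimodule $R^{\widehat{0,k}}(k(n-k))$ thus becomes $R'^{W_{\varpi_k}}(k(n-k))$, where $z$ acts by $t_{-\varpi_k}z$ on the left and by $z$ on the right. Applying $w_0t_{\varpi_k}$ turns it into $B_V'$.

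By monoidality, tensor products of fundamental representations go to the reverse Bott--Samelson bimodules. Their graded additive Karoubi envelope is the $2$-category of maximally singular Soergel bimodules \cite[\S3.9]{ET}. Together with Lemma \ref{lem:full}, this proves Theorem \ref{thm:main}(5). We have not compared the images of individual webs with those chosen in \cite{ET}.

\end{document}
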